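\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\St}{\operatorname{St}}

\title[Homogeneous kissing configurations]{Lattices are exponentially
suboptimal for the homogeneous kissing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimensions $8$ and $24$, the optimal kissing configuration is the set of
minimal vectors of a lattice and has a transitive symmetry group. We prove
that these two properties are incompatible with optimality in all high
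dimensions. A set of minimal vectors of a lattice in $\R^n$ with a transitive
group of isometries has at most $\exp(O(n^{1-c}))$ elements, for an absolute
constant $c>0$, whereas nonlattice kissing configurations with a transitive
group can be exponentially large.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{kissing configuration} in $\R^n$ is a set of unit vectors at mutual
distance at least $1$. It records the directions in which one ball of a
packing touches its neighbors. The minimal vectors of a lattice $\Lambda$,
divided by their common length $\lambda(\Lambda)$, form such a configuration.
We call a finite subset of $\R^n$ \emph{homogeneous} if its group of
isometries acts transitively on it.

The $E_8$ and Leech lattices solve the sphere packing problem
\cite{V}, \cite{CKMRV}, and their minimal vectors form optimal kissing
configurations, both of which are homogeneous \cite{SPLAG}. The authors of
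\cite{CKMRV} record the common expectation that the algebraic constraints on
lattices keep them from being optimal in most dimensions. This is hard to
prove for any version of the problem in high dimensions, because it requires
an upper bound for lattices that lies below a lower bound for unrestricted
configurations. We prove such a bound for homogeneous kissing configurations.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that every homogeneous set of minimal
vectors of a lattice in $\R^n$ has at most $\exp\big(O(n^{1-c})\big)$
elements.
\end{theorem}

Without the lattice, homogeneous kissing configurations can be exponentially
large. By the Gilbert--Varshamov bound, for large $n$ there is a binary linear
code of length $n$ and minimum distance at least $n/4$ with more than
$2^{0.188n}$ words $w$. The vectors $n^{-1/2}((-1)^{w_1},\dots,(-1)^{w_n})$
then form a kissing configuration on which sign changes act transitively.
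Furthermore, optimal kissing configurations have at least
$(2/\sqrt3)^{n-o(n)}$ points (see \cite[Chapter~1]{SPLAG}). Thus, if one of
them comes from a lattice and $n$ is large, its symmetry group has more than
$2^{n/5}$ orbits. In particular, what happens in dimensions $8$ and $24$
happens in only finitely many dimensions.

For sixty years the largest known lattice kissing numbers in high dimensions
were those of the Barnes--Wall lattices, which are $\exp(\Theta(\log^2n))$ and
come from homogeneous configurations \cite{L}. Vl\u{a}du\c{t} \cite{Vl}
proposed a construction of exponential size from linear codes, but Bennett,
Golovnev, and Stephens-Davidowitz \cite{BGS} showed that the argument is
invalid. Recently Laarhoven and Kominers \cite{LK} and Bennett, Hhan, Li, and
Stephens-Davidowitz \cite{BHLS} reached $\exp(\Omega(\sqrt n))$.

Theorem~\ref{thm:main} falls short of the questions that motivate it. It does
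not show that lattices are suboptimal for packing density, and it does not
decide whether a lattice with little symmetry can have exponentially many
minimal vectors. The value of $c$ that our proof gives is also very small.

We will deduce Theorem~\ref{thm:main} from the following statement, which
applies to homogeneous sets of any radius. All points of a homogeneous set are
at the same distance from its centroid, and we call that distance its
\emph{radius}.

\begin{theorem}\label{thm:short}
There is an absolute constant $C_0$ with the following property. Let $n\ge3$
and $S\ge2$, let $\Lambda$ be a lattice in $\R^n$, and let $X\subset\Lambda$ be
a homogeneous set of radius $R$ with $|X|\ge e^{n/S}$. Then
\[
\lambda(\Lambda)\le (S\log n)^{C_0}\,\frac{R}{\sqrt n}.
\]
\end{theorem}

The isometries of $X$ are not required to preserve $\Lambda$. The cube
$\{0,1\}^n\subset\Z^n$ has radius $\sqrt n/2$, so for sets of exponential size
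the bound is sharp up to the power of $\log n$.

The short vector will be an explicit signed sum of points of $X$. Suppose that
$X$ is the orbit of a vector $x$ under a group isomorphic to $\F_p^r$. The
characters occurring in $x$ then form a finite set in the dual space. Summing
$x$ over a subgroup of order $p^m$ removes every component except those whose
characters satisfy $m$ linear equations. We therefore want to isolate single
characters by very few equations. Section~\ref{sec:isolate} shows that this is
possible, by combining Kneser's theorem for products of codes \cite{MZ} with a
higher order version of an argument of Flanders \cite{F}.
Section~\ref{sec:abelian} extracts such a group from an arbitrary finite group
with a large orbit. That step relies, through \cite{GLMS}, on the
classification of finite simple groups, which also enters Green's work on the
width of transitive sets \cite{G}. The two parts are combined in
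Section~\ref{sec:proof}. Logarithms are natural, and implied constants are
absolute.

\section{Isolating points by linear equations}\label{sec:isolate}

Let $p$ be a prime and $Z$ a nonempty finite set. Throughout this section, $C$
is a subspace of $\F_p^Z$ that contains the constant functions and separates
the points of $Z$, and $k=\dim C$. For $Y\subseteq Z$ we write
$\rk Y=\dim C|_Y$. Rank is subadditive, and $\rk Y\ge2$ whenever $|Y|\ge2$. A
subset of $Z$ is \emph{cut out by $m$ equations} if it is the set of common
zeros of $m$ elements of $C$, some of which may be $0$. A point $z$ is
\emph{isolated by $m$ equations} if $\{z\}$ is such a subset. Because $C$
contains the constants, we may also use equations $f=a$ with $f\in C$ and
$a\in\F_p$.

\begin{proposition}\label{prop:isolate}
There is an absolute constant $C_1$ such that at least $k/32$ points of $Z$
are each isolated by $m$ equations, for some $m$ with
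\[
p^m\le\big(p\,|Z|/k\big)^{C_1}.
\]
\end{proposition}

We will need two known results. For a field $K$ and subspaces $U,V$ of $K^Y$,
let $UV$ denote the span of the pointwise products of their elements, and let
$\St(V)=\{f\in K^Y: fV\subseteq V\}$. Mirandola and Z\'emor \cite{MZ} proved
that
\begin{equation}\label{eq:kneser}
\dim UV\ge\dim U+\dim V-\dim\St(UV)
\end{equation}
whenever $U$ and $V$ are nonzero. Note that $\St(V)$ is a subalgebra of $K^Y$,
so it consists of the functions that are constant on the blocks of a partition
of $Y$. The space $V$ is the direct sum of its restrictions to these blocks,
and the stabilizer of each restriction consists only of the constants.

The second result is the Schwartz--Zippel lemma with multiplicities
\cite{DKSS}: if $P$ is a nonzero polynomial of degree at most $d$ in $k$
variables over $\F_q$, then its average order of vanishing at the points of
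$\F_q^k$ is at most $d/q$.

For the rest of the section we fix a real number $A\ge8$, an integer $j\ge1$,
and a power $q=p^e$ with the following properties:
\begin{enumerate}
\item[(P1)] $q\ge16jA$;
\item[(P2)] at most $(j+1)/(4A)$ of the integers $0,1,\dots,j$ have base $p$
digit sum less than $32A^2$;
\item[(P3)] $q\le(A/4)^{C_2}\le p^{C_2}$, where $C_2$ is an absolute constant.
\end{enumerate}
Lemma~\ref{lemma:parameters} shows that such a choice exists for every $p$.

\begin{lemma}\label{lemma:dichotomy}
At least one of the following statements holds.
\begin{enumerate}
\item[(a)] There is a partition of $Z$ into sets, each cut out by $e$
equations, whose ranks add up to at least $Ak/2$.
\item[(b)] At least $k/8$ points of $Z$ are each isolated by $e+2$ equations.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the algebraic closure of $\F_p$, and let $C_K\subseteq K^Z$ be the
$K$-span of $C$. For $\varphi\in C_K$ define
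\[
W(\varphi)=C_K+\varphi C_K+\dots+\varphi^jC_K.
\]
For each $Y\subseteq Z$, the dimension of $W(\varphi)|_Y$ attains its maximum
on a nonempty Zariski open subset of $C_K$. Fix $\varphi$ in the intersection
of these finitely many open sets, and put $W=W(\varphi)$ and $D=\dim W$.

We first specialize $\varphi$ to $\F_q$. Choose a basis $f_1,\dots,f_k$ of $C$,
and consider the matrix with columns $\psi^if_a$ for $0\le i\le j$ and
$1\le a\le k$, where $\psi\in C_K$ varies. One of its $D\times D$ minors is a
nonzero polynomial of degree at most $jD$ in the coordinates of $\psi$. A
determinant vanishes to order at least the corank of its matrix, so this minor
vanishes at $\psi$ to order at least $D-\dim W(\psi)$. Hence there is an
element $\psi$ in the $\F_q$-span of $C$ with
\begin{equation}\label{eq:special}
\dim W(\psi)\ge(1-j/q)D.
\end{equation}
Call the nonempty level sets of $\psi$ \emph{cells}. Expanding $\psi$ in a
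basis of $\F_q$ over $\F_p$ shows that each cell is cut out by $e$ equations.
Since $\psi$ is constant on each cell,
\begin{equation}\label{eq:cells}
W(\psi)\subseteq\bigoplus_{\text{cells }F}C_K|_F.
\end{equation}
If $D\ge Ak$, then (a) follows from \eqref{eq:special}, \eqref{eq:cells}, and
(P1). From now on we assume that $D<Ak$, and we prove (b).

Choose $Z_0\subseteq Z$ to maximize $\dim W|_{Z_0}-4A\rk Z_0$. Comparing with
the empty set gives $\rk Z_0<k/4$, and comparing with $Z_0\cup Y$ gives
\begin{equation}\label{eq:extremal}
\dim W|_{Z_0\cup Y}-\dim W|_{Z_0}\le4A\rk Y
\qquad\text{for all }Y\subseteq Z.
\end{equation}
Let $C'$ be the subspace of $C_K$ that vanishes on $Z_0$, so that
$\dim C'>3k/4$.

For a polynomial $P$ of degree at most $j$ with coefficients in $C'$, expand
\[
P(\varphi+\tau)=P_0+P_1\tau+\dots+P_j\tau^j
\]
in $K^Z[\tau]$. Each $P_t$ lies in $W$ and vanishes on $Z_0$, and the linear
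map $P\mapsto(P_0,\dots,P_j)$ is injective. Thus, the spaces
\[
J_t=\{P_t: P_0=\dots=P_{t-1}=0\}
\]
satisfy
\[
\sum_{t=0}^j\dim J_t=(j+1)\dim C'>\tfrac34(j+1)k
\qquad\text{and}\qquad\dim J_t<Ak.
\]
It follows that $\dim J_t\ge k/2$ for more than $(j+1)/(4A)$ values of $t$. By
(P2) we can fix such a $t$ whose base $p$ digit sum $s$ is at least $32A^2$.
Write $J=J_t$.

We claim that
\begin{equation}\label{eq:inclusion}
C_K^sJ\subseteq W,
\end{equation}
where $C_K^s$ denotes the product of $s$ copies of $C_K$. Let $P$ satisfy
$P_0=\dots=P_{t-1}=0$, and let $f\in C_K$. Choose polynomials $Q_1,\dots,Q_D$
of degree at most $j$ with coefficients in $C_K$ whose values at $\varphi$ form
a basis of $W$. For each nonzero $\varepsilon\in K$, the $D+1$ vectors
\[
Q_1(\varphi+\varepsilon f),\ \dots,\ Q_D(\varphi+\varepsilon f),\
\varepsilon^{-t}P(\varphi+\varepsilon f)
\]
lie in $W(\varphi+\varepsilon f)$, and so they are linearly dependent by the
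maximality of $D$. Their entries are polynomials in $\varepsilon$, so they
remain dependent at $\varepsilon=0$, where the last vector equals $f^tP_t$.
Hence $f^tP_t\in W$.

Now write $f=\sum_a\mu_af_a$ and $t=\sum_it_ip^i$ with $0\le t_i<p$. The
functions $f_a$ take values in $\F_p$, so
\[
f^t=\prod_i\Big(\sum_a\mu_a^{p^i}f_a\Big)^{t_i}.
\]
Expand the $i$th factor by the multinomial theorem, with exponents $m_{i,a}$
adding up to $t_i$. The multinomial coefficients are nonzero modulo $p$
because $t_i<p$. Different arrays $(m_{i,a})$ give different monomials in
$\mu_1,\dots,\mu_k$, because the $m_{i,a}$ are the base $p$ digits of the
exponent of $\mu_a$. Since $K$ is infinite, $W$ contains the coefficient in
$f^tP_t$ of each monomial. It therefore contains $P_t$ times any product of $s$
of the functions $f_a$, which proves \eqref{eq:inclusion}.

Next we show that $W$ contains many coordinate vectors. Let $Y$ be the support
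of $J$, and view $V=C_K^sJ$ as a subspace of $K^Y$. It contains $J$. Let
$Y_1,Y_2,\dots$ be the blocks of the partition of $Y$ determined by $\St(V)$.
For $l\le s$, a function that stabilizes $(C_K^lJ)|_{Y_i}$ also stabilizes
$V|_{Y_i}$ and is therefore constant. Applying \eqref{eq:kneser} $s$ times
gives $\dim V|_{Y_i}\ge s(\rk Y_i-1)$. If $|Y_i|\ge2$, the right side is at
least $(s/2)\rk Y_i$. The union $Y'$ of the blocks with at least two points
thus satisfies
\[
\rk Y'\le\frac{2\dim V}{s}\le\frac{2D}{s}<\frac{k}{16A}.
\]
Because $J$ is a subspace of $W$ that vanishes on $Z_0$, \eqref{eq:extremal}
implies that $\dim J|_{Y'}<k/4$. Consequently the set $T=Y\setminus Y'$ has
more than $k/4$ points. Each of them is a block on its own, so $W$ contains
every function supported on $T$.

It remains to transfer this information to the cells. We have
$\dim W|_{Z\setminus T}=D-|T|$, and hence
$\dim W(\psi)|_{Z\setminus T}\le D-|T|$ by the choice of $\varphi$. By
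\eqref{eq:special} and (P1), the elements of $W(\psi)$ supported on $T$ form a
space of dimension at least
\[
|T|-jD/q\ge|T|-k/16.
\]
For a cell $F$, let $B_F$ be the space of functions in $C|_F$ supported on
$T\cap F$, and let $\delta_F=|T\cap F|-\dim B_F$. These dimensions are
unchanged by extending scalars to $K$, so \eqref{eq:cells} gives
$\sum_F\delta_F\le k/16$.

Choose $I\subseteq T\cap F$ such that restriction is an isomorphism from $B_F$
to $\F_p^I$, and let $I'=(T\cap F)\setminus I$, which has $\delta_F$ points.
The subspace of $B_F$ that vanishes on $I'$ has dimension at least
$|T\cap F|-2\delta_F$, so its support is a subset of $I$ with at least that
many points. For $z$ in this support, choose $g_1\in B_F$ that is $1$ at $z$
and $0$ on $I'$, and $g_2\in B_F$ that is $1$ at $z$ and $0$ on the rest of
$I$. Then $z$ is the only point of $F$ at which $g_1=g_2=1$, so it is isolated
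in $Z$ by $e+2$ equations. Summing over the cells yields at least
$|T|-k/8>k/8$ such points.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:isolate}]
We construct successive partitions of $Z$, beginning with the trivial
partition at stage $0$. At stage $i$, each part is cut out by $ie$ equations,
and the sum $\rho_i$ of the ranks of the parts is at least $(A/4)^ik$. Apply
Lemma~\ref{lemma:dichotomy} to each part $F$ and the space $C|_F$. If the parts
satisfying (a) have total rank at least $3\rho_i/4$, we subdivide them and
obtain $\rho_{i+1}\ge(3A/8)\rho_i$.

Since $\rho_i\le|Z|$, this must fail at some stage $i$, and
$(A/4)^i\le|Z|/k$ at that stage. The parts satisfying (b) then have total rank
at least $\rho_i/4\ge k/4$. Hence at least $k/32$ points are isolated by
$m=ie+e+2$ equations, and (P3) gives
\[
p^m=q^{i+1}p^2\le(|Z|/k)^{C_2}\,p^{C_2+2}.\qedhere
\]
\end{proof}

The case $j=t=1$ of \eqref{eq:inclusion} is an instance of the argument of
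Flanders \cite{F}: in a linear space of maps over a large field, every map
sends the kernel of a map of greatest rank into the image of that map. Using
only this case would increase the total rank by a constant factor per equation,
while each equation costs a factor of $p$ in Section~\ref{sec:proof}. The
higher Taylor coefficients are what make the gain a power of the cost,
uniformly in $p$.

\section{Elementary abelian symmetries}\label{sec:abelian}

A large group can have small orbits, and a large orbit need not come from an
abelian normal subgroup. In this section we show that a large orbit
nevertheless contains a large orbit of an elementary abelian group. We say that
$G$ is a \emph{product} of subgroups $M_1,\dots,M_\ell$ if every element of $G$
has the form $g_1\cdots g_\ell$ with $g_i\in M_i$.

\begin{lemma}\label{lemma:nilpotent}
For $n\ge3$, every finite subgroup $G$ of $\GL_n(\Q)$ is a product of
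$O(\log^3n)$ nilpotent subgroups.
\end{lemma}

\begin{proof}
By a theorem of Garonzi, Levy, Mar\'oti, and Simion \cite{GLMS}, every finite
group of order at most $N$, where $N\ge16$, is a product of
$O((\log\log N)^2)$ solvable subgroups. The group $G$ preserves a lattice and
acts faithfully on its reduction modulo $3$, so $|G|\le3^{n^2}$. Thus, $G$ is a
product of $O(\log^2n)$ solvable subgroups.

A solvable subgroup $H$ of $\GL_n(\CC)$ has derived length $O(\log n)$
\cite{N}. Suppose $H$ is finite, let $H'$ be its derived subgroup, and let $M$
be a minimal subgroup with $H=MH'$. By minimality, $M\cap H'$ lies in every
maximal subgroup of $M$. Hence $M$ is abelian modulo its Frattini subgroup, and
so it is nilpotent. By induction on the derived length, $H$ is a product of
$O(\log n)$ nilpotent subgroups.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $n\ge3$ and $S\ge2$, and let $X\subset\Q^n$ be an orbit of a finite
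subgroup $G$ of $\GL_n(\Q)$ with $|X|\ge e^{n/S}$. For some
$L=O\big((S\log^4n)^4\big)$, there exist a subspace $V\subseteq\Q^n$, a point
$x\in X\cap V$, a prime $p\le L$, and an elementary abelian $p$-subgroup $E$ of
$\GL(V)$ of rank at least $n/L$, such that every element of $E$ is the
restriction of an element of $G$ and only the identity of $E$ fixes $x$.
\end{proposition}

\begin{proof}
Write $G=M_1\cdots M_\ell$ as in Lemma~\ref{lemma:nilpotent}. Then $|X|$ is at
most the product over $i$ of the largest size of an $M_i$-orbit in $X$. We
therefore have a nilpotent subgroup $M$ and a point $x\in X$ with
$\log|Mx|\ge n/(\ell S)$. Set
\[
b=4\ell S\log n.
\]

We begin by making the irreducible constituents small. Decompose $\CC^n$ into
irreducible representations of $M$, and suppose one of them has dimension
greater than $b$. Irreducible representations of nilpotent groups are monomial,
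so this one is induced from a maximal subgroup, which is normal and has prime
index at most $n$. Replace $M$ with that subgroup and refine the decomposition.
The chosen summand splits. By Clifford's theorem, every summand either stays
irreducible or splits into summands of at most half its dimension.

Repeat this step as long as possible. Among all the summands that ever occur,
those with dimension in $(2^ib,2^{i+1}b]$ are not nested, so there are at most
$n/(2^ib)$ of them. The process therefore stops after at most $2n/b$ steps. It
yields a subgroup $M_0$ of index at most $n^{2n/b}=e^{n/(2\ell S)}$ in the
original group $M$, whose irreducible constituents in $\CC^n$ all have
dimension at most $b$.

Let $V$ be the $\Q$-span of $M_0x$, and let $N$ be the image of $M_0$ in
$\GL(V)$. Then
\begin{equation}\label{eq:Nlarge}
\log|N|\ge\log|M_0x|\ge\frac{n}{2\ell S}.
\end{equation}
For each prime $p$, let $E_p$ be the group of central elements of $N$ of order
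dividing $p$, let $r_p$ be its rank, and put $r=\sum_pr_p$. A central element
that fixes $x$ fixes all of $M_0x$ and is therefore the identity. It remains
only to find a small prime $p$ for which $r_p$ is large.

The image of $N$ in an irreducible constituent of $V\otimes\CC$ is a group of
monomial matrices of some size $d\le\min(b,n)$. In each coordinate, its
diagonal subgroup acts through a cyclic group generated by an eigenvalue of a
rational $n\times n$ matrix. The order $h$ of that cyclic group satisfies
$\phi(h)\le n$, where $\phi$ is Euler's function, and so $h\le2n^2$. Hence the
image has order at most $d!\,(2n^2)^d\le n^{4b}$.

Choosing constituents one at a time, we can find at most $r$ of them whose
common kernel meets $\prod_pE_p$ trivially. That kernel is then trivial,
because a nontrivial normal subgroup of a finite nilpotent group contains a
central element of prime order. Thus, $|N|\le n^{4br}$, and \eqref{eq:Nlarge}
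gives
\[
r\ge\frac{n}{8\ell Sb\log n}=\frac{n}{2b^2}.
\]

Finally, decompose $V$ into rational irreducible representations of the abelian
group $\prod_pE_p$. In each of them the image is cyclic of some squarefree
order $h$, and the dimension is $\phi(h)$, which is at least the sum of $p-1$
over the odd primes $p$ dividing $h$. By faithfulness, $p$ divides $h$ for at
least $r_p$ of the summands. Hence $r_2\le n$ and $\sum_{p>2}(p-1)r_p\le n$, so
$\sum_ppr_p\le4n$. The primes greater than $16b^2$ therefore contribute at most
$n/(4b^2)\le r/2$ to $r$. It follows that some prime $p\le16b^2$ has
$r_p\ge n/(64b^4)$, and we take $E=E_p$ and $L=64b^4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first prove Theorem~\ref{thm:short}. Translate $X$ so that its centroid is
the origin. Its points now have length $R$ and lie in the $\Q$-span of
$\Lambda$, and their differences still lie in $\Lambda$. The isometries of $X$
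act linearly on its $\Q$-span. Letting them act trivially on a rational
complement exhibits $X$ as an orbit of a finite subgroup of $\GL_n(\Q)$. Let
$V$, $x$, $p$, $E$, and $L$ be given by Proposition~\ref{prop:abelian}, and let
$r\ge n/L$ be the rank of $E$. The space $V$ constructed there is spanned by
points of $X$, so $E$ acts on it by isometries.

Let $E^*$ be the space of homomorphisms from $E$ to $\F_p$, and let
$\zeta=e^{2\pi i/p}$. In $V\otimes\CC$ we have an orthogonal decomposition
\[
x=\sum_{\eta\in E^*}x_\eta,\qquad
\text{where }hx_\eta=\zeta^{\eta(h)}x_\eta\text{ for all }h\in E.
\]
At most $n$ of the components are nonzero. The corresponding characters span
$E^*$, since only the identity fixes $x$. Choose a basis of $E^*$ among them.
By averaging, there is an element $g\in E$ at which at least $r/2$ members of
this basis are nonzero. Define
\[
Z=\{\eta/\eta(g): x_\eta\ne0,\ \eta(g)\ne0\}\subseteq E^*,
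\]
and let $C$ be the space of functions $\xi\mapsto\xi(h)$ on $Z$, for $h\in E$.
This space separates points, and $h=g$ gives the constant function $1$. Its
dimension $k$ is at least $r/2\ge n/(2L)$, while $|Z|\le n$.

For $\xi\in Z$, let
\[
w(\xi)=\sum_{a\in\F_p^\times}|x_{a\xi}|^2.
\]
These numbers are positive, and their sum is at most $R^2$ because distinct
points of $Z$ are not proportional. By Proposition~\ref{prop:isolate}, at least
$k/32$ points of $Z$ are each isolated by $m$ equations, where
$p^m\le(2L^2)^{C_1}$. One such point $\xi$ satisfies
\[
w(\xi)\le\frac{32R^2}{k}\le\frac{64LR^2}{n}.
\]
Its equations come from $m$ elements of $E$. They generate a subgroup $U$ of
order at most $p^m$, and $\xi$ is the only point of $Z$ that vanishes on $U$.

Now consider
\[
u=\sum_{h\in U}(hx-ghx).
\]
This vector is a sum of differences of points of $X$, and so it lies in
$\Lambda$. Its component at $\eta$ is $|U|(1-\zeta^{\eta(g)})x_\eta$ if $\eta$
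vanishes on $U$, and $0$ otherwise. That component is nonzero exactly when
$x_\eta\ne0$ and $\eta$ is a nonzero multiple of $\xi$. Therefore
\[
0<|u|^2\le4|U|^2w(\xi)\le256\,L\,(2L^2)^{2C_1}\frac{R^2}{n}.
\]
Since $L=O\big((S\log^4n)^4\big)$ and $S\log n\ge2$, this proves
Theorem~\ref{thm:short}.

To deduce Theorem~\ref{thm:main}, let $X$ be a homogeneous set of at least two
minimal vectors of $\Lambda$. The centroid minimizes the mean squared distance
to $X$, so the radius of $X$ is at most $\lambda(\Lambda)$. Applying
Theorem~\ref{thm:short} with $S=\max(2,n/\log|X|)$ gives
\[
\sqrt n\le(S\log n)^{C_0}.
\]
For large $n$ this rules out $S=2$, and so
\[
\log|X|\le n^{1-1/(2C_0)}\log n.
\]
Each of the remaining dimensions has a finite kissing number, so
Theorem~\ref{thm:main} holds with any $c<1/(2C_0)$. \qed

\medskip

The same argument applies to periodic packings. Suppose the centers of a
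packing form $N$ cosets of its full lattice of translations $\Lambda$. The
symmetries of the packing that fix a given center permute these cosets. Hence
each of their orbits on the touching balls splits into at most $N$ homogeneous
sets, each of which lies in a single coset and has radius at most
$\lambda(\Lambda)$. The orbit thus has at most $N\exp(O(n^{1-c}))$ elements. In
particular, an exponentially large orbit of contacts requires exponentially
many translates.

\appendix
\section{Choice of parameters}

Here we verify that the parameters used in Section~\ref{sec:isolate} exist. We
have not tried to make the constants efficient.

\begin{lemma}\label{lemma:parameters}
There is an absolute constant $C_2$ such that for every prime $p$ there exist
$A\ge8$, $j\ge1$, and $q=p^e$ satisfying \textup{(P1)}, \textup{(P2)}, and
\textup{(P3)}.
\end{lemma}

\begin{proof}
Suppose first that $p\ge2^{80}$, so that $p^{1/10}\ge256$. Take
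\[
A=p^{1/5},\qquad j=\lfloor p^{7/10}\rfloor,\qquad q=p.
\]
Then $16jA\le16p^{9/10}\le p$, which is (P1). An integer $t$ with
$0\le t\le j$ is its own digit sum, and
\[
32A^2+1\le33p^{2/5}\le\frac{p^{1/2}}{4}\le\frac{j+1}{4A},
\]
which gives (P2). Finally $p^{1/6}\le A/4\le p$, so (P3) holds for any
$C_2\ge6$.

For $p<2^{80}$, let $f=2^{13}$ and take
\[
A=8,\qquad j=p^f-1,\qquad q=p^{f+7}.
\]
Condition (P1) holds because $p^7\ge128=16A$. The $f$ digits of a uniformly
random integer in $[0,j]$ are independent, and each is nonzero with probability
at least $1/2$. The number of nonzero digits therefore has mean at least $4096$
and variance at most $2048$. By Chebyshev's inequality, it is less than
$2048=32A^2$ with probability at most $1/2048<1/(4A)$, which gives (P2). Since
$A/4=2\le p$, condition (P3) holds with $C_2=80(f+7)$.
\end{proof}

\end{document}
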